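# A Single Cell in an Arrangement of Simplices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set of $n$ simplices of dimension $d-1$ cuts $\mathbb{R}^d$ into cells. We study how complex one such cell can be. For $d\ge 3$, the known bounds are $\Omega(n^{d-1}\alpha(n))$ and $O(n^{d-1}\log n)$, where $\alpha$ is the inverse Ackermann function. Pach and Sharir conjectured that the lower bound is the truth, and we prove this for every fixed $d$. We first consider segments in $\mathbb{R}^2$, and bound the complexity of a set of regions in terms of how many of them a random sample of the segments encloses. We then turn to $\mathbb{R}^d$, where a linking argument shows that a random sample encloses very few of the faces that matter. We also obtain an $O(n^{d-1}\alpha(n))$ bound for the zone of a convex surface in an arrangement of hyperplanes.

## 1 Introduction

A *cell* in an arrangement of surfaces is a connected component of the space that remains when the surfaces are removed. Cells describe what can be reached without a collision. For example, when a polyhedral robot translates among polyhedral obstacles, its contact positions form a collection of polygons in $\mathbb{R}^3$. The positions that it can reach form a single cell in their arrangement.

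An arrangement of $n$ simplices in $\mathbb{R}^d$ can have $\Theta(n^d)$ vertices, but only a small fraction of them can lie on one cell. Determining this fraction is a basic question about arrangements.

**Single cells.** In the plane the answer is known: one cell in an arrangement of $n$ segments has worst case complexity $\Theta(n\alpha(n))$ [12, 16]. The planar construction extends to a lower bound of $\Omega(n^{d-1}\alpha(n))$ for $(d-1)$-simplices in $\mathbb{R}^d$, and Pach and Sharir [11] conjectured a matching upper bound. The best upper bound that we know of is $O(n^{d-1}\log n)$, proved by Aronov and Sharir [3] in 1994. Their logarithm comes from the *popular* two-dimensional faces, which are those that the cell surrounds on all sides. One plane may contain many popular faces, so the planar bound does not apply to them directly.

**Jumps between faces.** Our way of handling these faces resembles the analysis of central trajectories by van Kreveld, Löffler, and Staals [10]. They allow a trajectory to jump over distances up to $\varepsilon$, so that each maximal $\varepsilon$-connected set of entities behaves like a single envelope. They then distinguish heavy and light envelopes, and pay for the heavy ones with crossings that are hidden from the envelope.

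In our setting, a jump goes from one popular face to another, and its length is the number of segments that it crosses. We group the faces into connected sets for all thresholds at once, and pay for most jumps with endpoints and edges hidden from the faces. The light sets need a new ingredient, which is a homological bound on how many of them can be enclosed. Once all jumps are paid for, the popular faces in a plane merge into one, and the planar bound applies.

**Related work.** Pach and Sharir [11] and Edelsbrunner [7] prove the $O(n^{d-1}\alpha(n))$ bound for the upper envelope of simplices. Aronov and Sharir first obtained a bound of roughly $n^{7/3}$ for a cell among triangles [2], and later the bound above [3]. Tagansky [15] developed another technique for problems of this kind. For algebraic surface patches of bounded degree, the bound $O(n^{d-1+\varepsilon})$ is due to Halperin and Sharir [9] for $d=3$, and to Basu [4] in general. Aronov, Pellegrini, and Sharir [1] show that the zone of a convex surface among $n$ hyperplanes has complexity $O(n^{d-1}\log n)$. Raz [13] removes the logarithm for the part outside the surface.

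Popular faces, and the induction in Section 3.3, come from [1, 3]. Our sampling arguments are in the style of Clarkson and Shor [6]. Cutting segments to merge faces was used for zones of curves in [8]. Charging a vertex to a face of which it is an extreme point follows Seidel [14].

**Problem description.** Fix $d\ge3$. A *plate* is a $(d-1)$-dimensional convex polytope in $\mathbb{R}^d$. We are given a set $\mathcal T$ of $n$ plates and a cell $\mathcal C$ of their arrangement. As is customary, we assume general position: affine hulls of faces of distinct plates intersect transversally or not at all.

For $I\subseteq\mathcal T$, let $H_I$ be the intersection of the plates in $I$, with $H_\emptyset=\mathbb{R}^d$. If $H_I$ is nonempty, it has dimension $d-|I|$. A *face of $H_I$* is a connected component of its relative interior minus the plates outside $I$. Near a point of such a face, the plates of $I$ cut space into $2^{|I|}$ *orthants*. The face is *popular* if all these orthants lie in $\mathcal C$. This does not depend on the choice of the point.

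The faces with $|I|=d$ are the *inner vertices*. If the plates are simplices, every other vertex of the arrangement is determined by at most $d-1$ of them, and each vertex is incident to $O(1)$ faces. Hence the complexity of $\mathcal C$ is at most proportional to $n^{d-1}$ plus the number of inner vertices on its boundary.

For a finite set $S$, we write $S_p$ for a random subset that contains each element independently with probability $p$. All hidden constants depend only on $d$.

**Outline and results.** Section 2 gives two bounds on the complexity of a set of marked regions among segments in $\mathbb{R}^2$. Section 3 applies them to the popular faces, and shows that the worst case complexity of a cell is $\Theta(n^{d-1}\alpha(n))$. Section 4 treats zones. The upper bound for a cell relies on two known results:

- The unbounded face in an arrangement of $N$ segments in the plane has $O(N\alpha(N))$ edges [12].
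- A finite union of convex polytopes is homotopy equivalent to its nerve (see [5]).

## 2 Segments in $\mathbb{R}^2$

Let $L$ be a finite set of segments such that no two are collinear, no three share a point, and no endpoint lies on another segment. The crossings cut the segments into *edges*. The components of the complement of the segments are *regions*. Each edge has two *sides*, each facing a region. Each endpoint is surrounded by one region, and we say that it lies in that region.

Some regions of $L$ are *marked*, and the unbounded region is always among them. For $R\subseteq L$, a region of $R$ is marked if it contains a marked region of $L$. We write

- $K(R)$ for the number of sides of edges of $R$ that face a marked region, and
- $\kappa(R)$ for the number of *bounded* marked regions of $R$.

**Observation 1.** *A region in which $r$ endpoints lie can be cut into at most $r+1$ convex pieces, each bordering at most one edge of any segment. The same holds for a component of the interior of a convex polygon minus the segments, where $r$ counts only endpoints in the interior of the polygon.*

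*Proof.* Prolong the segments beyond these endpoints, one at a time, until they hit a segment, an earlier prolongation, or the boundary of the polygon. Each step adds at most one piece, and no reflex angles remain. Suppose that a piece borders two edges of a segment $\ell$. Then a crossing of $\ell$ with another segment lies in the relative interior of a side of the piece. That other segment would enter the piece. □

**Lemma 2.** *At most $6|R|+3\kappa(R)+3$ edges of $R$ face marked regions on both sides.*

*Proof.* Cut the marked regions into at most $2|R|+\kappa(R)+1$ convex pieces. Each edge in question lies between two distinct pieces. Two convex pieces border each other along at most one line, and hence along at most one edge. The edges thus define a simple planar graph on the pieces. □

### 2.1 Short gaps

Fix a segment $\ell$ and one of its sides, and list the edges of $\ell$ that face a marked region on that side. Two consecutive edges in this list form a *pair*. The *gap* of the pair is the set of segments that cross $\ell$ between its two edges. Gaps are nonempty, and $K(L)$ exceeds the number of pairs by at most $2|L|$.

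**Lemma 3.** *Let $0<c\le 1/2$ be a constant, and let $\Delta\ge2$ be a power of two. Then*
$$K(L)=O\Big(|L|\log\Delta+\sum_{D=1,2,4,\dots,\Delta/2}D\cdot\mathbb E\,\kappa(L_{c/D})+\Delta\cdot\mathbb E\,K(L_{1/\Delta})\Big).$$

*Proof.* First consider the pairs whose gap has size in $[D,2D)$, and let $R=L_{c/D}$. A pair on $\ell$ *succeeds* if $R$ contains $\ell$ and exactly one segment $g$ of the gap. This has probability at least
$$\frac cD\cdot D\cdot\frac cD\Big(1-\frac cD\Big)^{2D}\ \ge\ \frac{c^2}{4D}.$$
In that case, take the edge of $g$ in $R$ that leaves $\ell\cap g$ on the chosen side of $\ell$. It faces marked regions on both sides. This edge and its end $\ell\cap g$ determine the pair. By Lemma 2, at most $O(|R|+\kappa(R))$ pairs succeed. So the number of pairs in this range is $O(|L|+D\cdot\mathbb E\,\kappa(L_{c/D}))$.

Next consider the pairs whose gap has size at least $\Delta$, and let $R=L_{1/\Delta}$. Now a pair succeeds if $R$ contains $\ell$ and at least one segment of the gap. This has probability at least $1/(2\Delta)$. Assign to each successful pair the edge of $R$ that contains its second edge, together with the chosen side. These sides face marked regions, and they are distinct. So there are at most $2\Delta\cdot\mathbb E\,K(L_{1/\Delta})$ such pairs. □

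### 2.2 Connecting the marked regions

The *distance* between two regions of $L$ is the least number of edges that we must cross to walk from one to the other. Let $t\ge2$ be a power of two. A *$t$-cluster* is a maximal set of marked regions that is connected by jumps over distances at most $16t$. A cluster is *free* if it does not contain the unbounded region.

Let $Z$ be a free $t$-cluster. Its *neighborhood* consists of the regions at distance at most $4t$ from $Z$. Its *ring* consists of those at distance in $[t,4t]$. The neighborhoods of distinct free $t$-clusters are disjoint, and they contain only bounded regions. Within the neighborhood of $Z$, the distance to $Z$ equals the distance to the nearest marked region.

We call $Z$

- *crowded* if more than $t$ endpoints lie in its ring,
- *heavy* if more than $t^2$ segments border its neighborhood, and
- *light* if it is neither.

Let $x_t$, $y_t$, and $z_t$ be the numbers of crowded, heavy, and light free $t$-clusters, respectively. Sums over $t$ always range over powers of two.

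**Lemma 4.** *We have $\sum_t t\,x_t\le6|L|$.*

*Proof.* For each $t$, an endpoint lies in at most one ring. If it does, its distance to the nearest marked region lies in $[t,4t]$. This holds for at most three values of $t$. □

**Lemma 5.** *We have $t\,y_t=O(\mathbb E\,K(L_{1/t}))$.*

*Proof.* Let $Z$ be a heavy cluster, and let $\ell$ be a segment that borders its neighborhood. Choose a shortest walk from $Z$ to a region that borders $\ell$, and an edge $e(Z,\ell)$ of $\ell$ with a side facing that region. The walk crosses at most $4t$ segments, and does not cross $\ell$.

Suppose that $m$ segments cross $\ell$ between $e(Z,\ell)$ and $e(Z',\ell)$, where $Z\ne Z'$. By walking along $\ell$, we get from $Z$ to $Z'$ with at most $8t+m+1$ crossings. Hence $m\ge8t$.

Order the chosen edges along each segment, and let $R=L_{1/t}$. We say that $(Z,\ell)$ *succeeds* if

1. $R$ contains $\ell$,
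2. $R$ contains no segment crossed by the chosen walk, and
3. $R$ contains a segment that crosses $\ell$ between $e(Z,\ell)$ and the previous chosen edge, if there is one.

At least $4t$ of the segments in condition 3 are not crossed by the walk. So the probability of success is at least $\frac1t(1-\frac1t)^{4t}(1-e^{-4})=\Omega(1/t)$.

Each success gives an edge of $R$ that faces a marked region, and by condition 3 these edges are distinct. There are at least $t^2y_t$ pairs $(Z,\ell)$, and the bound follows. □

**Lemma 6.** *For every $0<\gamma<1$ there is a $t_\gamma\ge 2$ such that $z_t\le2\,\mathbb E\,\kappa(L_{t^{-\gamma}})$ for all $t\ge t_\gamma$.*

*Proof.* Let $R=L_{t^{-\gamma}}$. Fix a light cluster $Z$ and a marked region $f\in Z$. Let $L'$ be the set of segments that have no endpoint in the ring of $Z$. Then $|L\setminus L'|\le t$. We say that $Z$ *leaks* if the region of $R\cap L'$ that contains $f$ meets a region of $L$ at distance at least $4t$ from $Z$.

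Suppose that $Z$ leaks. Then some path from $f$ to such a region avoids $R\cap L'$. A shortest path among segments bends only at their endpoints. By perturbing one, we get a polygonal path that avoids $R\cap L'$, crosses the edges of $L$ transversally, and bends only in regions of $L$ in which an endpoint of $R\cap L'$ lies. None of its bends is in the ring.

Let $u$ be a point of the path just after it first enters a region at distance $4t$ from $Z$. Let $w$ be the start of the straight link that contains $u$. The region of $w$ is at distance less than $4t$ from $Z$ and is not in the ring. So it is at distance less than $t$.

Hence $wu$ crosses more than $3t$ distinct segments, all of which border the neighborhood of $Z$. At least $2t$ of them are in $L'$, and none of those is in $R$.

Among $m$ segments, the subset crossed by a generic segment $wu$ is determined by three things: the cells of $w$ and of $u$ in the arrangement of the $m$ supporting lines, and the way in which the line through $w$ and $u$ splits the $2m$ endpoints. So there are $O(m^6)$ possible subsets. Here $m\le t^2$, and thus
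$$\Pr[Z\text{ leaks}]=O\big(t^{12}\exp(-2t^{1-\gamma})\big).$$
This is at most $1/2$ once $t$ is large enough.

If $Z$ does not leak, the region of $R$ that contains $f$ meets only regions in the neighborhood of $Z$. It is therefore bounded and marked. Distinct clusters give distinct regions of $R$. □

**Theorem 7.** *Let $0<\gamma<1$, and let $t_0\ge t_\gamma$ be a power of two. Then*
$$K(L)=O(\alpha(|L|))\cdot\Big(|L|+t_0\,\kappa(L)+\sum_{t\ge t_0}\big(t\cdot\mathbb E\,\kappa(L_{t^{-\gamma}})+\mathbb E\,K(L_{1/t})\big)\Big).$$

*Proof.* To *open* an edge, we delete a short piece from its interior. This adds one segment. Opening at most $16t_0\kappa(L)$ edges connects each $t_0$-cluster. If all $t$-clusters are connected, then at most $32t(x_t+y_t+z_t)$ further openings connect all $2t$-clusters. For large $t$ there are no free clusters, so eventually all marked regions merge with the unbounded one.

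By Lemmas 4, 5, and 6, the final number $N$ of segments is at most a constant times the expression in parentheses. No edge needs to be opened twice, so $N\le|L|+|L|^2$ and $\alpha(N)=O(\alpha(|L|))$. Every side counted by $K(L)$ contributes a distinct side to the new unbounded region. That region has $O(N\alpha(N))$ edges. □

## 3 Simplices in $\mathbb{R}^d$

Let $H_I$ have dimension at least two, and let $R\subseteq\mathcal T$. The *trace* of a plate $g\notin I$ is $H_I\cap g$. We write $\mathcal A_I(R)$ for the arrangement formed by the traces of $R\setminus I$ in the affine hull of $H_I$. Its *regions* are the components of the complement of these traces.

Exactly one region is unbounded, and it contains all points outside $H_I$. The bounded regions lie in $H_I$. Every face of $H_I$ lies in one region.

### 3.1 Enclosed popular faces

For $I\neq\emptyset$, let $b_I(R)$ be the number of bounded regions of $\mathcal A_I(R)$ that contain a popular face of $H_I$. Popularity always refers to the full set $\mathcal T$ and the cell $\mathcal C$, and never to $R$. We set $b_I(R)=0$ if $I=\emptyset$ or $H_I=\emptyset$.

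**Lemma 8.** *Let $2\le j\le d-1$ and $|I|=d-j-1$. For disjoint sets $R,Q\subseteq\mathcal T\setminus I$ we have*
$$\sum_{g\in Q}b_{I\cup\{g\}}(R)\ \le\ \binom{|R|}{j}+b_I(R\cup Q).$$

*Proof.* We may assume that $H_I$ is nonempty. We work in its affine hull, which has dimension $j+1$.

The left side counts pairs $e=(g,\varphi_e)$, where $\varphi_e$ is a bounded region of $\mathcal A_{I\cup\{g\}}(R)$ that contains a popular face. Choose a point $x_e$ in that face. It lies on no plate outside $I\cup\{g\}$. The points of $H_I$ near $x_e$, on either side of $g$, lie in popular faces of $H_I$.

Form a multigraph whose nodes are the regions of $\mathcal A_I(R\cup Q)$ that contain a popular face. Each pair $e$ is an arc, and it joins the regions on the two sides of $x_e$. There are at most $b_I(R\cup Q)+1$ nodes. This also holds for $I=\emptyset$, since then $\mathcal C$ is the only popular face. A spanning forest thus has at most $b_I(R\cup Q)$ arcs. Let $E$ be the set of the other arcs. We show that $|E|\le\binom{|R|}j$.

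For $e\in E$, realize its fundamental cycle by a closed polygonal curve $\lambda_e$. We choose the curve so that it meets the traces of $R\cup Q$ only at the points $x_{e'}$ of the arcs on this cycle, once each and transversally. The point $x_{e'}$ lies in $\varphi_{e'}$, and in the closure of no other $\varphi_{e''}$. Hence $\lambda_e$ crosses $\varphi_e$ exactly once and misses $\varphi_{e'}$ for all other $e'\in E$. It also misses the union $U$ of the traces of $R$.

View $\varphi_e$ as a polyhedral $j$-chain over $\mathbb Z_2$. Its boundary is a $(j-1)$-cycle in $U$. We claim that these cycles, for $e\in E$, are independent in the homology of $U$.

Otherwise, there are a nonempty set $E'\subseteq E$ and a polyhedral $j$-chain $\psi$ in $U$ such that $\psi+\sum_{e\in E'}\varphi_e$ is a $j$-cycle. For $e\in E'$, the curve $\lambda_e$ crosses this cycle exactly once. But in $\mathbb{R}^{j+1}$, a closed curve crosses a $j$-cycle an even number of times. This proves the claim.

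The set $U$ is a union of at most $|R|$ convex polytopes. Its nerve has at most $\binom{|R|}{j}$ simplices of dimension $j-1$. By the nerve theorem, this bounds the rank of the $(j-1)$-st homology of $U$, and thus $|E|$. □

For $2\le j\le d-1$, let
$$B_j(p)=\sum_{|I|=d-j}\mathbb E\,b_I(\mathcal T_p).$$

**Lemma 9.** *For $2\le j\le d-1$ there are constants $\delta_j>0$ and $0<p_j\le1/2$ such that $B_j(p)=O(p^{\,j-1+\delta_j}\,n^{d-1})$ for all $0<p\le p_j$.*

*Proof.* Independently put each plate in $R$ with probability $p$, in $Q$ with probability $q$, and otherwise in neither. The value $b_{I\cup\{g\}}(R)$ does not depend on the choice made for $g$. Apply Lemma 8 to $R\setminus I$ and $Q\setminus I$, take expectations, and sum over all $I$ of size $d-j-1$. This gives
$$q\,B_j(p)\ \le\ p^{\,j}n^{d-1}+B_{j+1}(p+q),$$
where the last term is absent for $j=d-1$. In that case we take $q=1/2$, and get the claim with $\delta_{d-1}=1$.

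For smaller $j$ we use downward induction. Take $q=p^{\,j/(j+\delta_{j+1})}\ge p$, and let $p$ be so small that $2q\le p_{j+1}$. Then
$$B_{j+1}(p+q)=O(q^{\,j+\delta_{j+1}}n^{d-1})=O(p^{\,j}n^{d-1}).$$
Dividing by $q$ gives the claim with $\delta_j=\delta_{j+1}/(j+\delta_{j+1})$. □

We only need the case $j=2$. With $\delta=\delta_2$, it states that
$$B_2(p)=O(p^{1+\delta}n^{d-1})\qquad\text{for }0<p\le p_2. \tag{1}$$

### 3.2 Complexity of the popular 2-faces

Let $|I|=d-2$, with $H_I$ nonempty. The nonempty traces are segments that satisfy the assumptions of Section 2. In $\mathcal A_I(\mathcal T)$, we mark the unbounded region and every bounded region that is a popular face. Then every popular face of $H_I$ lies in a marked region.

Let $K_I(R)$ be the quantity $K$ of Section 2 for the traces of $R$. The corresponding quantity $\kappa$ is $b_I(R)$.

**Lemma 10.** *We have $\sum_{|I|=d-2}K_I(\mathcal T)=O(n^{d-1}\alpha(n))$.*

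*Proof.* Define
$$k(p)=\sum_{|I|=d-2}\mathbb E\,K_I(\mathcal T_p),\qquad M=\sup_{0<p\le1}\frac{k(p)}{p\,n^{d-1}}.$$
The supremum is finite, because $K_I(R)\le2|R|^2$. We show that $M=O(\alpha(n))$.

We choose the following parameters:

- $\gamma=(1+\delta/2)/(1+\delta)$,
- $t_0$, the least power of two that is at least $\max\{M,t_\gamma\}$, and
- $\Delta$, the least power of two that is at least $\max\{t_0^{1/\delta},1/p_2\}$.

Note that $\log\Delta=O(\log(M+2))$.

Let $q\le1/\Delta$. Apply Theorem 7 to the traces of $\mathcal T_q$ in every $H_I$, take expectations, and sum over $I$. Sampling from a sample multiplies the two rates. By (1) and the definition of $M$, we get
$$\begin{aligned}
k(q)&=O(\alpha(n))\cdot\Big(q\,n^{d-1}+t_0B_2(q)+\sum_{t\ge t_0}\big(t\,B_2(qt^{-\gamma})+k(q/t)\big)\Big)\\
&=O(q\,n^{d-1}\alpha(n))\cdot\Big(1+t_0q^{\delta}+\sum_{t\ge t_0}t^{-\delta/2}+\frac{M}{t_0}\Big)\\
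&=O(q\,n^{d-1}\alpha(n)).
\end{aligned}$$

Now let $p\le1$ be arbitrary. Apply Lemma 3, with $c=p_2$, to the traces of $\mathcal T_p$. By (1), each of the $\log\Delta$ terms $D\cdot B_2(cp/D)$ is $O(p\,n^{d-1})$. Therefore
$$k(p)=O\big(p\,n^{d-1}\log\Delta+\Delta\,k(p/\Delta)\big)=O\big(p\,n^{d-1}(\log\Delta+\alpha(n))\big).$$
Taking the supremum gives $M=O(\log(M+2)+\alpha(n))$. Hence $M=O(\alpha(n))$, and the lemma is the case $p=1$. □

### 3.3 Complexity of the cell

Give each plate a positive and a negative side, so that orthants correspond to sign vectors. For $\sigma\in\{+,-,0\}^I$, a face of $H_I$ is *$\sigma$-good* if $\mathcal C$ contains every orthant that agrees with $\sigma$ on its nonzero entries.

A *$j$-corner* is a pair $(v,\tau)$, where $v$ is a $\tau$-good inner vertex and $\tau$ has exactly $j$ nonzero entries. Let $V_j(\mathcal T)$ be the number of $j$-corners. Every inner vertex on the boundary of $\mathcal C$ gives a $d$-corner.

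A $2$-corner is an angle of a popular 2-face, and each side of an edge is incident to at most two such angles. So Lemma 10 gives
$$V_2(\mathcal T)=O(n^{d-1}\alpha(n)). \tag{2}$$

For $3\le j\le d$ we count 2-faces instead of corners. For a 2-face $\varphi$ of $H_I$, let $r(\varphi)$ be the number of endpoints of traces that are interior to $H_I$ and surrounded by $\varphi$. Define
$$\Phi_{I,\sigma}(\mathcal T)=\sum_{\varphi\ \sigma\text{-good}}\big(1+r(\varphi)\big),\qquad \Phi_j(\mathcal T)=\sum_{I,\sigma}\Phi_{I,\sigma}(\mathcal T).$$
The second sum ranges over all $I$ of size $d-2$ and all $\sigma$ with exactly $j-2$ nonzero entries. When we remove a plate from $\mathcal T$, we replace $\mathcal C$ by the cell that contains it.

**Lemma 11.** *For $3\le j\le d$ we have $V_j(\mathcal T)\le2\Phi_j(\mathcal T)$.*

*Proof.* Fix a generic vertical direction, and let $(v,\tau)$ be a $j$-corner. For each plate $g$ with $\tau_g\ne0$, there is an edge that leaves $v$ along the other $d-1$ plates, to side $\tau_g$ of $g$. As $j\ge3$, two of these edges both go up or both go down.

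Let $I$ consist of the $d-2$ plates that contain both edges, and let $\sigma$ be the restriction of $\tau$ to $I$. The angle between the two edges belongs to a $\sigma$-good face $\varphi$ of $H_I$. This angle, together with $I$ and $\sigma$, determines $(v,\tau)$.

Cut $\varphi$ into at most $1+r(\varphi)$ convex pieces, using Observation 1. Then $v$ is the lowest or the highest point of a piece inside this angle. Each piece has only one point of either kind. □

**Lemma 12.** *Let $|I|=d-2$ and $a\in\mathcal T\setminus I$. Let $m(I,\sigma,a)$ be the number of edges on the trace of $a$ that have $\sigma$-good faces of $H_I$ on both sides. Then*
$$\Phi_{I,\sigma}(\mathcal T)\le\Phi_{I,\sigma}(\mathcal T\setminus\{a\})+m(I,\sigma,a)+2.$$

*Proof.* Every $\sigma$-good face for $\mathcal T$ lies in a $\sigma$-good face $\varphi$ for $\mathcal T\setminus\{a\}$. The trace $s$ of $a$ cuts $\varphi$ into faces. We call these *good* or *bad*, according to whether they are $\sigma$-good for $\mathcal T$.

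The edges of $s$ in $\varphi$ define a connected graph on these faces. Take a spanning tree, and let $m_\varphi$ be the number of its arcs that join two good faces. By Observation 1, a bad face $\psi$ borders at most $1+r(\psi)$ edges of $s$. Counting the arcs of the tree, we get
$$\#\text{good}+\#\text{bad}-1\ \le\ m_\varphi+\sum_{\psi\text{ bad}}\big(1+r(\psi)\big).$$
It follows that
$$\sum_{\psi\text{ good}}\big(1+r(\psi)\big)\ \le\ 1+m_\varphi+\sum_{\text{all }\psi}r(\psi).$$
The last sum is $r(\varphi)$ plus the number of endpoints of $s$ in $\varphi$. Summing over $\varphi$ proves the lemma. □

**Lemma 13.** *For $2\le j\le d$ we have $V_j(\mathcal T)=O(n^{d-1}\alpha(n))$.*

*Proof.* We use induction on $j$, starting from (2). Let $j\ge3$.

Consider an edge counted by $m(I,\sigma,a)$, where $\sigma$ has $j-2$ nonzero entries. Unless this edge is the whole trace of $a$, one of its ends is an inner vertex $v$, at which a plate $g$ crosses it. Extend $\sigma$ by a zero for $a$, and by the side of $g$ on which the edge lies. This yields a $(j-1)$-corner at $v$, and each corner arises in $O(1)$ ways. By induction, the sum of all values $m(I,\sigma,a)$ is $O(n^{d-1}\alpha(n))$.

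Let $\Phi_j(n)$ be the maximum of $\Phi_j$ over all sets of $n$ plates and all cells. Summing Lemma 12 over $I$, $\sigma$, and $a$ gives
$$(n-d+2)\,\Phi_j(n)\ \le\ n\,\Phi_j(n-1)+O(n^{d-1}\alpha(n)).$$
For $n\ge d-1$, divide by $(n-d+2)\binom n{d-2}=n\binom{n-1}{d-2}$. We obtain
$$\frac{\Phi_j(n)}{\binom n{d-2}}\ \le\ \frac{\Phi_j(n-1)}{\binom{n-1}{d-2}}+O(\alpha(n)).$$
Since $\Phi_j(d-2)=O(1)$, it follows that $\Phi_j(n)=O(n^{d-1}\alpha(n))$. Lemma 11 completes the induction. □

For completeness, we recall the known lower bound. Take $n$ segments whose unbounded region has $\Omega(n\alpha(n))$ crossings on its boundary [16], and multiply each segment by a box in $\mathbb{R}^{d-2}$. For each of the $d-2$ new axes, add $n$ parallel box-shaped plates that cut through all these prisms.

Every crossing now yields $n^{d-2}$ inner vertices. All of them lie on the unbounded cell, since we can escape from them parallel to the original plane. Triangulating and perturbing the plates gives $O(n)$ simplices in general position with the same property. Together with Lemma 13 for $j=d$, this gives our main result.

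**Theorem 14.** *For fixed $d\ge3$, a cell in an arrangement of $n$ plates in general position in $\mathbb{R}^d$ has $O(n^{d-1}\alpha(n))$ inner vertices. In particular, a single cell in an arrangement of $n$ simplices of dimension $d-1$ has worst case complexity $\Theta(n^{d-1}\alpha(n))$.*

## 4 Extensions

The bound on inner vertices does not depend on the number of facets of the plates. This gives one further application.

**The zone of a convex surface.** Consider $n$ hyperplanes in general position and a convex body $X$ with no vertex of the arrangement on its boundary. The *zone* of $\partial X$ consists of the cells that meet $\partial X$.

Choose a convex polytope $X'$ in the interior of $X$ that has, in its own interior, all vertices of the arrangement that lie in $X$. Replace each hyperplane that contains such vertices by a generic plate in $X'$ that has them in its relative interior. Discard the other hyperplanes.

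A cell of the zone avoids the plates and has points outside $X'$. So it lies in the unbounded cell of the plates. By Theorem 14, the zone has $O(n^{d-1}\alpha(n))$ vertices inside $X$. Raz [13] shows that the part of the zone outside $X$ has complexity $O(n^{d-1})$. We obtain the following improvement of the bound of [1] for convex surfaces.

**Corollary 15.** *For fixed $d\ge3$, the zone of a convex surface in an arrangement of $n$ hyperplanes in general position in $\mathbb{R}^d$ has complexity $O(n^{d-1}\alpha(n))$.*

We do not know whether the factor $\alpha(n)$ is needed here.

**Curved surfaces.** Our proof uses that the traces are straight, in Observation 1 and Lemma 6, and that the plates are convex, in Lemma 8. It therefore leaves the $O(n^{d-1+\varepsilon})$ bound for algebraic surface patches [4, 9] unchanged.
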